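\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}
\title[Concentration of circuit complexity]{Complexity of random Boolean functions: Concentration of the circuit size and of the number of AND gates}
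\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The circuit size of a uniformly random Boolean function of $n$ variables is asymptotic to $2^n/n$. We prove that it lies with high probability in a deterministic interval of length $(1+o(1))n$. The bounded differences inequality gives a length of order $n2^{n/2}$. Given the parity of the number of ones in the truth table, the fluctuations are $O(\sqrt n)$, with exponential tails. For the multiplicative complexity, which is of order $2^{n/2}$, the conditional variance is at most $3$. Both results rest on a dimension-free Poincar\'e inequality for a random Toffoli gate. We also show that the attainable circuit sizes never skip two consecutive integers.
\end{abstract}
\maketitle

\section{Introduction}
The complexity of a typical Boolean function has been studied since the work of Shannon \cite{Sha} and Lupanov \cite{Lup}, who showed that almost all functions of $n$ variables need $(1+o(1))2^n/n$ gates. Laws of large numbers of this kind are known for many models of computation. Much less is known about the fluctuations. The complexity of a function is a minimum over a doubly exponential family of circuits, and almost nothing is known about the minimisers.

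The subject of this paper is the width of the distribution of this minimum. We bound it without locating its centre. We first fix the model.

\begin{definition}[Circuit size and multiplicative complexity]
A circuit is a directed acyclic graph whose sources are the variables $x_1,\dots,x_n$ and the constants $0$ and $1$. Each other node, called a gate, applies an arbitrary binary Boolean operation to two earlier nodes. A circuit computes $f:\F^n\to\F^m$ if each coordinate of $f$ is computed at some node. The \emph{circuit size} $C(f)$ is the least number of gates in a circuit computing $f$. The \emph{multiplicative complexity} $M(f)$ is the least number of AND gates in a circuit that computes $f$ using only AND and XOR gates.
\end{definition}

\begin{definition}[Random functions]
Let $\cB=\cB_{n,m}$ be the set of all maps $f:\F^n\to\F^m$, and let $\P$ be the uniform measure on $\cB$. Set
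\begin{equation}
\Sigma(f)=\sum_{x\in\F^n}f(x)\in\F^m,\qquad \cB^0=\{f:\Sigma(f)=0\},\qquad \cB^1=\{f:\Sigma(f)\neq0\}.
\end{equation}
For $j\in\{0,1\}$, we write $\P_j$, $\E_j$ and $\Var_j$ for probability, expectation and variance conditioned on $\cB^j$.
\end{definition}

Note that $\P(\cB^0)=2^{-m}$. For $m=1$, the two classes consist of the functions with an even and with an odd number of ones. Throughout the paper, $n\geq 8$ and $m\geq1$.

\begin{thm}\label{thm:size}
There is an absolute constant $K$ such that, for $j\in\{0,1\}$ and all $t\geq0$,
\begin{equation}\label{eq:size}
\Var_j(C)\leq K(n+m),\qquad \P_j\left(|C-\E_jC|\geq t\sqrt{K(n+m)}\right)\leq4e^{-t}.
\end{equation}
Moreover, $|\E_1C-\E_0C|\leq n+m-1$.
\end{thm}

For $m=1$, the mean $\E C$ is the midpoint of $\E_0C$ and $\E_1C$, and so
\begin{equation}\label{eq:window}
\P\left(|C-\E C|\geq \frac n2+t\sqrt{K(n+1)}\right)\leq4e^{-t}.
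\end{equation}
Changing one entry of a truth table changes $C$ by $O(n)$. By \eqref{eq:window}, the same is typically true when all $2^n$ entries are resampled. For $m\geq\log_2n$, the class $\cB^0$ is so small that the theorem gives $\Var(C)=O(n+m)$ without conditioning.

When XOR gates are free, the fluctuations remain bounded as $n\to\infty$.

\begin{thm}\label{thm:mult}
For $j\in\{0,1\}$ and all $t\geq0$,
\begin{equation}\label{eq:mult}
\Var_j(M)\leq3,\qquad \P_j\left(|M-\E_jM|\geq t\sqrt3\right)\leq4e^{-t}.
\end{equation}
Moreover, $|\E_1M-\E_0M|\leq n-1$, and $\Var(M)\leq3+2^{-m}(n-1)^2$.
\end{thm}

In particular, for $\varepsilon\in(0,1/2)$, there is a set of $O(\log(1/\varepsilon))$ integers that contains the multiplicative complexity of all but an $\varepsilon$-fraction of $\cB_{n,m}$. The implied constant does not depend on $n$ or $m$.

The inequality behind Theorem~\ref{thm:size} also restricts which circuit sizes can fail to occur.

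\begin{cor}\label{cor:gaps}
Let $m=1$. For $j\in\{0,1\}$ and every integer $s\geq0$,
\begin{equation}\label{eq:gaps}
\P_j(s<C\leq s+2)\geq\frac{\P_j(C\leq s)\,\P_j(C>s)}{K(n+1)}.
\end{equation}
For every integer $s$ with $0\leq s<\max_{f\in\cB}C(f)$, there is a function of $n$ variables with circuit size $s+1$ or $s+2$.
\end{cor}

We do not know whether the two conditional means are really far apart, nor whether $\Var_j(C)$ is really unbounded. Remark~\ref{rem:sharp} shows that neither the scale $n$ nor the scale $\sqrt n$ can be improved from the properties of $C$ that we use.

\subsection{Related work}
Counting arguments and explicit constructions locate $C(f)$, for almost all $f\in\cB_{n,1}$, up to an error of order $2^n/\mathrm{poly}(n)$; see \cite{Sha,Lup,LS}. Pippenger \cite{Pip} used martingales to prove concentration around an unknown mean for the length of the shortest disjunctive normal form. For circuit size, Golovnev, Ilango, Impagliazzo, Kabanets, Kolokolova and Tal \cite{GIIKKT} applied the bounded differences inequality to the entries of the truth table; see also \cite{Kri}. This gives a window of order $n2^{n/2}$, which is the best earlier bound that we are aware of.

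The multiplicative complexity of almost all $f\in\cB_{n,1}$ is of order $2^{n/2}$, by results of Nechiporuk \cite{Nec} and of Boyar, Peralta and Pochuev \cite{BPP}. Functions with several outputs are treated in \cite{BF}. For $m=1$, the window that bounded differences give for $M$ is larger than $M$ itself.

Gaps among the attainable circuit sizes were studied by McColl \cite{McC} and by Paterson and Wegener \cite{PW}. The latter showed that there are no gaps over a broad range of sizes, and that every gap has length less than $n$. By Corollary~\ref{cor:gaps}, every gap has length at most one. This qualitative statement needs only the connectivity of the graph of moves defined below, which is closely related to the classical fact that reversible gates generate the alternating group \cite{CG}.

The principle that a spectral gap implies concentration is due to Gromov and Milman \cite{GM}. We use it in the form given by Aida and Stroock \cite{AS}. The study of spectral gaps of random reversible circuits goes back to Gowers \cite{Gow}. Building on Kassabov's expanders \cite{Kas07}, Chen, Haah, Haferkamp, Liu, Metger and Tan \cite{CHHLMT} proved a gap of order at least $n^{-3}$ for local gates on the alternating group of $\F^n$. Together with \cite{GM}, their bound would give a window of order $n^{3/2}$ among functions with a prescribed number of ones. Caprace and Kassabov \cite{CK} proved property (T) for groups generated by polynomial transvections over larger prime fields.

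Our Poincar\'e inequality does not rely on these expansion results. Its proof follows the strategy used by Burger \cite{Bur}, Shalom \cite{Shl} and Kassabov \cite{Kas05} for relative property (T), in which one studies an almost invariant measure on the dual of an abelian normal subgroup. The new ingredient is an estimate on the drift of the algebraic degree in that dual. For Theorem~\ref{thm:size} we also use Kassabov's bound \cite{Kas05} on the Kazhdan constant of $\mathrm{SL}_k(\mathbb Z)$.

\subsection{Outline of Proof}
We consider transformations of $f$ that preserve its law and cost a bounded number of gates. The main one is composition with a Toffoli gate written in a random basis. It costs one AND gate, but it rearranges a constant fraction of the truth table. Theorem~\ref{thm:poincare} states that this move, together with two kinds of affine moves, has a spectral gap on each class $\cB^j$ that is independent of $n$ and $m$.

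Affine moves do not change $M$, so Theorem~\ref{thm:mult} follows directly. For $C$, a general change of basis may need almost $n^2$ gates. However, Kassabov's bound shows that its effect in $L^2$ is only $O(\sqrt n)$, and this gives Theorem~\ref{thm:size}.

To prove the spectral gap, we expand in the characters of the additive group $\cB$. These are indexed by polynomials $\xi:\F^n\to\F^m$, and the Toffoli gate acts on $\xi$ by substitution. If $1\leq\deg\xi\leq n-2$, the substitution is much more likely to raise the degree than to lower it. If $\deg\xi\geq n-1$, adding a random affine function changes the sign of the character with probability at least $1/4$. Only the constant polynomials remain, and their characters are functions of $\Sigma(f)$.

\textit{Structure of the paper:} Section~\ref{sec:size} states Theorem~\ref{thm:poincare} and deduces Theorem~\ref{thm:size} and Corollary~\ref{cor:gaps}. Theorem~\ref{thm:mult} is proved in Section~\ref{sec:mult}, and Theorem~\ref{thm:poincare} in Section~\ref{sec:poincare}. The appendix contains the standard passage from variance bounds to exponential tails.

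\section{Proof of Theorem~\ref{thm:size}}\label{sec:size}

\subsection{Moves that preserve the law}
We write $e_i$ for the standard basis vectors, both in $\F^n$ and in $\F^m$. An \emph{elementary matrix} is a linear map that adds one coordinate to a different coordinate. The Toffoli gate is the map $\tau_0(x)=x+x_2x_3e_1$ on $\F^n$.

\begin{definition}[Elementary moves]
The elementary moves are the following involutions of $\cB$:
\begin{enumerate}
\item[(E1)] $f\mapsto f\circ A$ and $f\mapsto Bf$, for elementary matrices $A\in\GL_n(\F)$ and $B\in\GL_m(\F)$;
\item[(E2)] $f\mapsto f+e_1$ and $f\mapsto f+x_1e_1$;
\item[(E3)] $f\mapsto f\circ\tau_0$.
\end{enumerate}
\end{definition}

For each elementary move $T$, a circuit for $Tf$ is obtained by attaching at most two gates to the inputs or outputs of a circuit for $f$. Since $T$ is an involution,
\begin{equation}\label{eq:lip}
|C(Tf)-C(f)|\leq2.
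\end{equation}

\begin{definition}[Random moves]\label{def:random}
Choose $v\in\F^n$ uniformly. Given $v$, choose $a$ and $b$ independently and uniformly among the linear forms on $\F^n$ that vanish at $v$. Set
\begin{equation}
\tau(x)=x+a(x)b(x)v.
\end{equation}
Further, set $h(x)=\ell(x)w$, where $\ell:\F^n\to\F$ is a uniformly chosen affine function and $w\in\F^m$ is uniform and independent of $\ell$. Finally, let $B$ be uniform in $\GL_m(\F)$. The random moves are $f\mapsto f\circ\tau$, $f\mapsto f+h$ and $f\mapsto Bf$.
\end{definition}

\begin{lemma}\label{lem:conj}
Every realisation of $\tau$ is an involution. It is either linear or of the form $A^{-1}\circ\tau_0\circ A$ with $A\in\GL_n(\F)$.
\end{lemma}
\begin{proof}
As $a(v)=b(v)=0$, we have $a\circ\tau=a$ and $b\circ\tau=b$. Hence $\tau\circ\tau$ is the identity. If $v=0$, $a=0$, $b=0$ or $a=b$, then $\tau$ is linear. Otherwise $a$ and $b$ are linearly independent, and there is a basis $y_1,\dots,y_n$ of the linear forms with $y_1(v)=1$, $y_2=a$, $y_3=b$ and $y_i(v)=0$ for $i\geq2$. The map $A=(y_1,\dots,y_n)$ satisfies $Av=e_1$ and $A\circ\tau=\tau_0\circ A$.
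\end{proof}

Composition with a permutation of $\F^n$ does not change $\Sigma(f)$, and neither does the addition of an affine function. Also, $\Sigma(Bf)=B\Sigma(f)$. Therefore all the moves above restrict to bijections of $\cB^j$ and preserve $\P_j$.

\subsection{Poincar\'e inequalities}
The next theorem is proved in Section~\ref{sec:poincare}. In its statement, the expectations also average over $\tau$, $h$ and $B$, which are independent of $f$.

\begin{thm}\label{thm:poincare}
For $j\in\{0,1\}$ and every $G:\cB^j\to\R$,
\begin{align}\label{eq:poincare}
\Var_j(G)\leq{}&3\,\E_j\left[(G(f\circ\tau)-G(f))^2\right]+2\,\E_j\left[(G(f+h)-G(f))^2\right]\nonumber\\
&+\tfrac12\,\E_j\left[(G(Bf)-G(f))^2\right].
\end{align}
\end{thm}

To pass from random moves to elementary ones, we use the following result.

\begin{thm}[{\cite[Theorem~A]{Kas05}}]\label{thm:kassabov}
Let $k\geq3$, and let $\rho$ be a unitary representation of $\mathrm{SL}_k(\mathbb Z)$ without non-zero invariant vectors. For every vector $u$ there is a matrix $A$, differing from the identity by a single off-diagonal entry $\pm1$, such that
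\[
\|\rho(A)u-u\|\geq\frac{\|u\|}{64\sqrt k+2850}.
\]
\end{thm}

\begin{lemma}\label{lem:linear}
Set $L=3500$ and let $k\geq1$. Let $\rho$ be a unitary representation of $\GL_k(\F)$, and suppose that $\|\rho(A)u-u\|\leq\varepsilon$ for all elementary matrices $A$. Then $\|\rho(A)u-u\|\leq L\sqrt k\,\varepsilon$ for all $A\in\GL_k(\F)$.
\end{lemma}
\begin{proof}
For $k\leq2$, every element is a product of at most three elementary matrices. For $k\geq3$, reduction modulo $2$ maps $\mathrm{SL}_k(\mathbb Z)$ onto $\GL_k(\F)$. Let $u'$ be the component of $u$ orthogonal to the invariant vectors, so that $\rho(A)u-u=\rho(A)u'-u'$ for all $A$. By Theorem~\ref{thm:kassabov}, $\|u'\|\leq(64\sqrt k+2850)\varepsilon$. Thus $\|\rho(A)u-u\|\leq2\|u'\|\leq L\sqrt k\,\varepsilon$.
\end{proof}

\begin{prop}\label{prop:local}
Set $K_0=156L^2$. For $j\in\{0,1\}$ and every $G:\cB^j\to\R$,
\begin{equation}\label{eq:local}
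\Var_j(G)\leq K_0(n+m)\max_T\E_j\left[(G(Tf)-G(f))^2\right],
\end{equation}
where the maximum is over the elementary moves.
\end{prop}
\begin{proof}
For a bijection $S$ of $\cB^j$, let $\delta(S)$ be the norm of $G\circ S-G$ in $L^2(\P_j)$. Since bijections preserve $\P_j$, the triangle inequality gives $\delta(S\circ S')\leq\delta(S)+\delta(S')$. Let $\varepsilon$ be the maximum of $\delta$ over the elementary moves, and set $\eta=L\sqrt{n+m}\,\varepsilon\geq\varepsilon$.

The groups $\GL_n(\F)$ and $\GL_m(\F)$ act unitarily on $L^2(\P_j)$, through the inputs and the outputs of $f$ respectively. By Lemma~\ref{lem:linear}, all maps $f\mapsto f\circ A$ and $f\mapsto Bf$ with $A$ and $B$ invertible have $\delta\leq\eta$. By Lemma~\ref{lem:conj}, every realisation of $f\mapsto f\circ\tau$ then has $\delta\leq3\eta$.

Next, let $\ell_0$ be a non-zero linear form and $w\neq0$. Choose invertible $A$ and $B$ with $(Ax)_1=\ell_0(x)$ and $Be_1=w$. Then
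\[
f+\ell_0w=B\left(B^{-1}f\circ A^{-1}+x_1e_1\right)\circ A,\qquad f+w=B\left(B^{-1}f+e_1\right).
\]
These two maps have $\delta\leq5\eta$ and $\delta\leq3\eta$, respectively. Hence every realisation of $f\mapsto f+h$ has $\delta\leq8\eta$. Theorem~\ref{thm:poincare} now gives
\[
\Var_j(G)\leq\left(3\cdot9+2\cdot64+\tfrac12\right)\eta^2\leq156L^2(n+m)\varepsilon^2.\qedhere
\]
\end{proof}

\subsection{Concentration}
\begin{proof}[Proof of Theorem~\ref{thm:size} using Theorem~\ref{thm:poincare}]
Set $K=4K_0$. The variance bound follows from Proposition~\ref{prop:local} with $G=C$ and from \eqref{eq:lip}. Next, take $G=e^{\lambda C/2}$ with $\lambda\in\R$. By Proposition~\ref{prop:local}, \eqref{eq:lip} and Lemma~\ref{lem:chain},
\[
\Var_j\left(e^{\lambda C/2}\right)\leq\frac{K(n+m)\lambda^2}{4}\,\E_j\left[e^{\lambda C}\right].
\]
The tail bound in \eqref{eq:size} follows from Lemma~\ref{lem:tails}.

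To compare the means, let $f$ have law $\P_0$, and let $w$ be an independent uniform element of $\F^m\setminus\{0\}$. Set
\begin{equation}\label{eq:coupling}
f'(x)=f(x)+x_1x_2\cdots x_n\,w.
\end{equation}
Then $\Sigma(f')=w$, and $f'$ has law $\P_1$. Each of $f$ and $f'$ is obtained from the other with $n-1$ AND gates and at most $m$ XOR gates. Therefore $|\E_1C-\E_0C|\leq n+m-1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gaps}]
Let $G$ be the indicator of $\{C\leq s\}$, and let $T$ be an elementary move. If $G(Tf)\neq G(f)$, then by \eqref{eq:lip} one of $C(f)$ and $C(Tf)$ lies in $\{s+1,s+2\}$. Thus
\[
\E_j\left[(G(Tf)-G(f))^2\right]\leq2\,\P_j(s<C\leq s+2),
\]
and \eqref{eq:gaps} follows from Proposition~\ref{prop:local}.

If $s\leq n-2$, the function $x_1\cdots x_{s+2}$ has circuit size exactly $s+1$, because it depends on $s+2$ variables. Now let $n-1\leq s<\max C$, and choose $j$ with $\P_j(C>s)>0$. The functions $0\in\cB^0$ and $x_1\cdots x_n\in\cB^1$ have circuit size at most $n-1$, so $\P_j(C\leq s)>0$ as well. The right-hand side of \eqref{eq:gaps} is therefore positive.
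\end{proof}

\begin{rem}
The same proof gives \eqref{eq:size} for circuits over any finite complete basis. The constant $K$ then depends on the basis, and the conditional means differ by $O(n+m)$.
\end{rem}

\begin{rem}\label{rem:sharp}
Let $m=1$. Regard $\pi_0=\Sigma(f)$ and $\pi_i=\Sigma(x_if)$, $1\leq i\leq n$, as integers in $\{0,1\}$, and set $F=n\pi_0+\pi_1+\dots+\pi_n$. A substitution that alters only $x_i$ can change only $\pi_i$, and the moves (E2) change none of these numbers. So $F$ changes by at most $1$ under each elementary move. It also changes by at most $2n$ when one entry of the truth table is flipped. Since $1,x_1,\dots,x_n$ are linearly independent, $\pi_0,\dots,\pi_n$ are independent fair bits under $\P$. Hence $\Var_j(F)=n/4$ and $\E_1F-\E_0F=n$. In particular, the factor of order $n$ in \eqref{eq:local} is necessary.
\end{rem}

\begin{rem}
The uniformity of $\P$ is essential. Let $m=1$, and let $g(p)$ and $V(p)$ be the mean and variance of $C$ when the entries of the truth table are independent and equal to $1$ with probability $p$. The derivative $g'(p)$ is the covariance of $C$ with the number of ones, divided by $p(1-p)$. By Cauchy--Schwarz, $g'(p)^2\leq2^nV(p)/(p(1-p))$. Integrating over $[0,1/2]$, and using $g(0)=0$ and $g(1/2)\sim2^n/n$, we obtain
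\[
\max_{0\leq p\leq1/2}V(p)\geq\left(\frac4{\pi^2}-o(1)\right)\frac{2^n}{n^2}.
\]
A bound that holds for every bias can therefore improve on the window $n2^{n/2}$ by at most a polynomial factor.
\end{rem}

\section{Proof of Theorem~\ref{thm:mult}}\label{sec:mult}
\begin{lemma}\label{lem:invariant}
Suppose that $F:\cB\to\R$ is invariant under the moves \textup{(E1)} and \textup{(E2)}, and that, for some $D>0$, $|F(f\circ\tau_0)-F(f)|\leq D$ for all $f$. Then, for $j\in\{0,1\}$ and $t\geq0$,
\[
\Var_j(F)\leq3D^2,\qquad\P_j\left(|F-\E_jF|\geq tD\sqrt3\right)\leq4e^{-t}.
\]
\end{lemma}
\begin{proof}
The moves (E1) and (E2) generate all invertible linear maps of the inputs and of the outputs, and all additions of affine functions. So the last two terms of \eqref{eq:poincare} vanish whenever $G$ is a function of $F$. By Lemma~\ref{lem:conj}, $|F(f\circ\tau)-F(f)|\leq D$ for every realisation of $\tau$. Taking $G=F$ in Theorem~\ref{thm:poincare} gives the variance bound. Taking $G=e^{\lambda F/2}$, and applying Lemma~\ref{lem:chain} for each fixed $\tau$, gives
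\[
\Var_j\left(e^{\lambda F/2}\right)\leq\frac{3D^2\lambda^2}4\,\E_j\left[e^{\lambda F}\right].
\]
The tail bound follows from Lemma~\ref{lem:tails}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
The moves (E1) and (E2) are involutions that need only XOR gates, and (E3) is an involution that needs one AND gate. Thus Lemma~\ref{lem:invariant} applies to $M$ with $D=1$, which proves \eqref{eq:mult}. The coupling \eqref{eq:coupling} uses $n-1$ AND gates, so $|\E_1M-\E_0M|\leq n-1$. Finally,
\[
\Var(M)=\sum_{j=0}^1\P(\cB^j)\Var_j(M)+\P(\cB^0)\P(\cB^1)(\E_1M-\E_0M)^2\leq3+2^{-m}(n-1)^2.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:poincare}}\label{sec:poincare}

\subsection{Drift of the degree}
Every $\xi\in\cB$ has a unique expansion
\[
\xi(x)=\sum_{I\subset\{1,\dots,n\}}c_Ix_I,\qquad x_I=\prod_{i\in I}x_i,\qquad c_I\in\F^m.
\]
We write $[\xi]_d$ for the sum of the terms with $|I|=d$. The degree $\deg\xi$ is the largest $d$ with $[\xi]_d\neq0$, and $\deg0=0$. Invertible linear substitutions preserve the degree. Note that $\Sigma(\xi)$ is the coefficient of $x_1\cdots x_n$.

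We use the following fact twice. If an $\F$-linear map is injective on a subspace of dimension $k$, then its rank is at least $k$, so it vanishes at a uniformly chosen point of its domain with probability at most $2^{-k}$.

\begin{lemma}\label{lem:derivative}
Let $\deg\xi=d\geq1$, and set $\partial_v\xi(x)=\xi(x+v)+\xi(x)$. Then $\deg\partial_v\xi\leq d-1$ for all $v$. If $v$ is uniform in $\F^n$, then $[\partial_v\xi]_{d-1}=0$ with probability at most $2^{-d}$.
\end{lemma}
\begin{proof}
Expanding each monomial of $\xi(x+v)$ gives the bound on the degree, together with
\[
[\partial_v\xi]_{d-1}=\sum_{|I|=d}c_I\sum_{i\in I}v_i\,x_{I\setminus\{i\}}.
\]
This is linear in $v$. Fix $I$ with $|I|=d$ and $c_I\neq0$. If $v$ is supported in $I$ and $i\in I$, the coefficient of $x_{I\setminus\{i\}}$ above equals $v_ic_I$. So the map is injective on the $d$-dimensional space of such $v$.
\end{proof}

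\begin{lemma}\label{lem:product}
Let $r:\F^N\to\F^m$ be non-zero and of degree $q<N$, and let $a$ be a uniform linear form on $\F^N$. Then $\deg(ar)=q+1$ with probability at least $1-2^{-(N-q)}$.
\end{lemma}
\begin{proof}
We always have $\deg(ar)\leq q+1$, and the map $a\mapsto[ar]_{q+1}$ is linear. Fix $J$ with $|J|=q$ such that $x_J$ has a coefficient $c_J\neq0$ in $r$. If $a=\sum_{l\notin J}a_lx_l$ and $i\notin J$, the coefficient of $x_{J\cup\{i\}}$ in $ar$ equals $a_ic_J$. So the map is injective on a subspace of dimension $N-q$.
\end{proof}

For fixed $\xi$, and $\tau$ as in Definition~\ref{def:random}, let $p_\pm(\xi)$ be the probability that $\deg(\xi\circ\tau)=\deg\xi\pm1$.

\begin{prop}\label{prop:drift}
Let $\deg\xi=d\geq1$.
\begin{enumerate}
\item[(i)] For every realisation of $\tau$, we have $|\deg(\xi\circ\tau)-d|\leq1$.
\item[(ii)] We have $p_-(\xi)\leq2^{-d-1}$. If $d=1$, then $p_-(\xi)=0$.
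\item[(iii)] If $d\leq n-2$, then $p_+(\xi)\geq(1-2^{-d})(1-2^{-(n-d)})(1-2^{-(n-d-1)})$.
\end{enumerate}
\end{prop}
\begin{proof}
Distinguishing the cases $a(x)b(x)=0$ and $a(x)b(x)=1$, we see that
\begin{equation}\label{eq:subst}
\xi\circ\tau=\xi+ab\,\partial_v\xi.
\end{equation}
By Lemma~\ref{lem:derivative}, $\deg(\xi\circ\tau)\leq d+1$. Since $\tau$ is a bijection, $\xi\circ\tau$ is not constant. This gives $p_-(\xi)=0$ for $d=1$. It also allows us to apply the upper bound to $\xi\circ\tau$ in place of $\xi$. As $\tau$ is an involution, we get $d\leq\deg(\xi\circ\tau)+1$, which proves (i).

Call $v$ \emph{good} if $[\partial_v\xi]_{d-1}\neq0$. By Lemma~\ref{lem:derivative}, this has probability at least $1-2^{-d}$. The functions $a$, $b$ and $\partial_v\xi$ are invariant under translation by $v$, so \eqref{eq:subst} yields $\partial_v(\xi\circ\tau)=\partial_v\xi$. If $v$ is good, this forces $\deg(\xi\circ\tau)\geq d$. For any other $v$, the degree can drop only if
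\[
[ab\,\partial_v\xi]_d=[\xi]_d.
\]
For fixed $v$ and $a$, the left-hand side is linear in $b$, while the right-hand side is non-zero. A linear map takes a given non-zero value on at most half of its domain. Hence $p_-(\xi)\leq2^{-d}/2$, which proves (ii).

For (iii), condition on a good $v$. Then $v\neq0$, and after a linear change of coordinates we may assume $v=e_n$. The function $r=\partial_v\xi$ is non-zero, has degree $d-1$, and depends only on $x_1,\dots,x_{n-1}$. The forms $a$ and $b$ are independent and uniform in these $n-1$ variables. Apply Lemma~\ref{lem:product} first to $r$ and $a$, and then, on the event $\deg(ar)=d$, to $ar$ and $b$. We find that $\deg(abr)=d+1$ with probability at least $(1-2^{-(n-d)})(1-2^{-(n-d-1)})$. In that case $\deg(\xi\circ\tau)=d+1$ by \eqref{eq:subst}.
\end{proof}

We measure the drift with an exponential weight. Set
\begin{equation}
\varphi(\xi)=3^{-\deg\xi},\qquad\gamma(\xi)=1-\frac{\E[\varphi(\xi\circ\tau)]}{\varphi(\xi)},
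\end{equation}
where the expectation is over $\tau$.

\begin{lemma}\label{lem:weight}
We have $\gamma(\xi)=0$ if $\deg\xi=0$, $\gamma(\xi)\geq1/6$ if $1\leq\deg\xi\leq n-2$, and $\gamma(\xi)\geq-1/128$ if $\deg\xi\geq n-1$.
\end{lemma}
\begin{proof}
A constant $\xi$ satisfies $\xi\circ\tau=\xi$. For $d=\deg\xi\geq1$, Proposition~\ref{prop:drift}(i) gives
\[
\gamma(\xi)=\tfrac23\,p_+(\xi)-2\,p_-(\xi).
\]
We insert the bounds (ii) and (iii). If $d\geq n-1\geq7$, then $\gamma(\xi)\geq-2^{-d}\geq-1/128$. If $4\leq d\leq n-2$, then
\[
\gamma(\xi)\geq\frac23\cdot\frac{15}{16}\cdot\frac34\cdot\frac12-\frac1{16}=\frac{11}{64}>\frac16.
\]
If $d\leq3$, then $n-d\geq5$, and the product of the last two factors in (iii) is at least $\frac{31}{32}\cdot\frac{15}{16}>\frac9{10}$. Thus $\frac23p_+(\xi)\geq\frac35(1-2^{-d})$. For $d=1,2,3$, this bounds $\gamma(\xi)$ from below by $\frac3{10}$, $\frac9{20}-\frac14$ and $\frac{21}{40}-\frac18$, respectively. Each of these exceeds $1/6$.
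\end{proof}

\subsection{Fourier decomposition}
In this subsection, $f$ has law $\P$, and $\|\cdot\|$ is the norm of $L^2(\P)$. For $\xi\in\cB$, set
\[
\chi_\xi(f)=(-1)^{\sum_x\xi(x)\cdot f(x)}.
\]
These characters form an orthonormal basis. Fix $G:\cB\to\R$ and write $G=\sum_\xi\widehat G(\xi)\chi_\xi$. We split the expansion according to the degree:
\begin{equation}
G_0=\sum_{\deg\xi=0}\widehat G(\xi)\chi_\xi,\qquad W_{\mathrm{mid}}=\sum_{1\leq\deg\xi\leq n-2}\widehat G(\xi)^2,\qquad W_{\mathrm{top}}=\sum_{\deg\xi\geq n-1}\widehat G(\xi)^2.
\end{equation}
If $\xi$ is the constant $w$, then $\chi_\xi(f)=(-1)^{w\cdot\Sigma(f)}$. Hence $G_0=\E[G\mid\Sigma]$. Let $\Pi G$ be the function that equals $\E_jG$ on $\cB^j$. It is a function of $\Sigma$, so orthogonality gives
\begin{equation}\label{eq:split}
\|G-\Pi G\|^2=W_{\mathrm{mid}}+W_{\mathrm{top}}+\|G_0-\Pi G\|^2.
\end{equation}
Each term on the right corresponds to one random move. Write
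\begin{gather*}
\cE_\tau(G)=\E\left[(G(f\circ\tau)-G(f))^2\right],\qquad\cE_h(G)=\E\left[(G(f+h)-G(f))^2\right],\\
\cE_B(G)=\E\left[(G(Bf)-G(f))^2\right].
\end{gather*}

\begin{lemma}\label{lem:mid}
We have $W_{\mathrm{mid}}\leq3\,\cE_\tau(G)+\frac3{64}W_{\mathrm{top}}$.
\end{lemma}
\begin{proof}
We apply the Schur test with the weight $\varphi$. Fix a realisation of $\tau$. Since it is an involution, $\chi_\xi(f\circ\tau)=\chi_{\xi\circ\tau}(f)$. So the average of $G(f)G(f\circ\tau)$ over $f$ equals $\sum_\xi\widehat G(\xi)\widehat G(\xi\circ\tau)$. For every $\xi$,
\[
2\widehat G(\xi)\widehat G(\xi\circ\tau)\leq\widehat G(\xi)^2\,\frac{\varphi(\xi\circ\tau)}{\varphi(\xi)}+\widehat G(\xi\circ\tau)^2\,\frac{\varphi(\xi)}{\varphi(\xi\circ\tau)}.
\]
The bijection $\xi\mapsto\xi\circ\tau$ exchanges the two terms on the right, so they have the same sum over $\xi$. Summing, and then averaging over $\tau$, we obtain
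\[
\E\left[G(f)G(f\circ\tau)\right]\leq\sum_\xi\widehat G(\xi)^2\,(1-\gamma(\xi)).
\]
By Parseval's identity and Lemma~\ref{lem:weight},
\[
\cE_\tau(G)=2\|G\|^2-2\,\E\left[G(f)G(f\circ\tau)\right]\geq2\sum_\xi\widehat G(\xi)^2\gamma(\xi)\geq\tfrac13W_{\mathrm{mid}}-\tfrac1{64}W_{\mathrm{top}}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:top}
We have $W_{\mathrm{top}}\leq\cE_h(G)$.
\end{lemma}
\begin{proof}
Since $\chi_\xi(f+h)=\chi_\xi(h)\chi_\xi(f)$, Parseval's identity gives
\[
\cE_h(G)=4\sum_\xi\widehat G(\xi)^2\,\P\left(\chi_\xi(h)=-1\right).
\]
For $h=\ell w$, we have $\chi_\xi(h)=(-1)^{w\cdot\Sigma(\ell\xi)}$. If $\deg\xi=n$, then $\Sigma(\xi)\neq0$. If $\deg\xi=n-1$, choose $i$ such that $\prod_{l\neq i}x_l$ has a non-zero coefficient in $\xi$; this coefficient equals $\Sigma(x_i\xi)$. In both cases, $\ell\mapsto\Sigma(\ell\xi)$ is a non-zero linear map on the space of affine functions. So $\Sigma(\ell\xi)\neq0$ with probability at least $1/2$. Given this, $w\cdot\Sigma(\ell\xi)=1$ with probability $1/2$. Thus $\P(\chi_\xi(h)=-1)\geq1/4$ whenever $\deg\xi\geq n-1$.
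\end{proof}

\begin{lemma}\label{lem:bottom}
We have $\|G_0-\Pi G\|^2\leq\frac12\,\cE_B(G)$.
\end{lemma}
\begin{proof}
Write $G_0(f)=g(\Sigma(f))$. For fixed $B$, the map $f\mapsto Bf$ sends $\{\Sigma=z\}$ bijectively onto $\{\Sigma=Bz\}$. The conditional expectation of $G(Bf)-G(f)$, given $B$ and $\Sigma(f)$, is therefore $g(B\Sigma(f))-g(\Sigma(f))$. By Jensen's inequality,
\[
\cE_B(G)\geq\E\left[\left(g(B\Sigma(f))-g(\Sigma(f))\right)^2\right].
\]
On $\cB^0$, the integrand vanishes, and so does $G_0-\Pi G$. Conditioned on $\cB^1$, the vectors $\Sigma(f)$ and $B\Sigma(f)$ are independent and uniform in $\F^m\setminus\{0\}$, because $\GL_m(\F)$ acts transitively on this set. The right-hand side thus equals $2\,\P(\cB^1)\Var_1(G_0)=2\|G_0-\Pi G\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poincare}]
Inserting Lemmas~\ref{lem:mid}, \ref{lem:top} and~\ref{lem:bottom} into \eqref{eq:split}, we get
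\begin{equation}\label{eq:global}
\|G-\Pi G\|^2\leq3\,\cE_\tau(G)+2\,\cE_h(G)+\tfrac12\,\cE_B(G)
\end{equation}
for every $G:\cB\to\R$. Given a function on $\cB^j$, extend it by zero to $\cB$. The left-hand side of \eqref{eq:global} then equals $\P(\cB^j)\Var_j(G)$. Since the random moves preserve both classes, the right-hand side equals $\P(\cB^j)$ times the right-hand side of \eqref{eq:poincare}. Dividing by $\P(\cB^j)$ gives \eqref{eq:poincare}.
\end{proof}

\section{Appendix}
\subsection{From variances to exponential tails}
The following two lemmas are the standard argument of \cite{GM,AS}, which we include in order to fix the constants. In both, $F$ is a real function on a finite probability space.

\begin{lemma}\label{lem:chain}
Let $T$ be a measure-preserving map with $|F\circ T-F|\leq D$. Then, for all $\lambda\in\R$,
\[
\E\left[\left(e^{\lambda(F\circ T)/2}-e^{\lambda F/2}\right)^2\right]\leq\frac{D^2\lambda^2}4\,\E\left[e^{\lambda F}\right].
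\]
\end{lemma}
\begin{proof}
By convexity, $|e^y-e^z|\leq|y-z|(e^y+e^z)/2$ for real $y,z$. Hence $(e^y-e^z)^2\leq(y-z)^2(e^{2y}+e^{2z})/2$. Take $y=\lambda(F\circ T)/2$ and $z=\lambda F/2$, and use that $F\circ T$ and $F$ have the same law.
\end{proof}

\begin{lemma}\label{lem:tails}
Let $\sigma>0$, and suppose that $\Var(e^{\lambda F/2})\leq\frac14\sigma^2\lambda^2\,\E[e^{\lambda F}]$ for all $\lambda\in\R$. Then $\P(|F-\E F|\geq t\sigma)\leq4e^{-t}$ for all $t\geq0$.
\end{lemma}
\begin{proof}
The hypothesis is unchanged when a constant is added to $F$, so assume $\E F=0$. With $Z(\lambda)=\E[e^{\lambda F}]$, it reads
\[
\left(1-\sigma^2\lambda^2/4\right)Z(\lambda)\leq Z(\lambda/2)^2.
\]
We iterate this, starting from $\lambda=\pm1/\sigma$. Since $Z(\lambda)=1+O(\lambda^2)$ as $\lambda\to0$, we have $Z(2^{-k}\lambda)^{2^k}\to1$. Using $-\log(1-y)\leq4y/3$ for $0\leq y\leq1/4$, we obtain
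\[
\log Z(\pm1/\sigma)\leq-\sum_{k\geq0}2^k\log\left(1-4^{-k-1}\right)\leq\frac43\sum_{k\geq0}2^k4^{-k-1}=\frac23<\log2.
\]
By Markov's inequality, each of the two tails has probability at most $2e^{-t}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} S.~Aida and D.~Stroock. Moment estimates derived from Poincar\'e and logarithmic Sobolev inequalities. \emph{Math. Res. Lett.}, 1:75--86, 1994.
\bibitem{BF} J.~Boyar and M.~G. Find. Multiplicative complexity of vector valued Boolean functions. arXiv:1407.6169.
\bibitem{BPP} J.~Boyar, R.~Peralta, and D.~Pochuev. On the multiplicative complexity of Boolean functions over the basis $(\wedge,\oplus,1)$. \emph{Theoret. Comput. Sci.}, 235:43--57, 2000.
\bibitem{Bur} M.~Burger. Kazhdan constants for $\mathrm{SL}(3,\mathbb Z)$. \emph{J. Reine Angew. Math.}, 413:36--67, 1991.
\bibitem{CK} P.-E. Caprace and M.~Kassabov. Tame automorphism groups of polynomial rings with property (T) and infinitely many alternating group quotients. arXiv:2210.00730.
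\bibitem{CHHLMT} C.-F. Chen, J.~Haah, J.~Haferkamp, Y.~Liu, T.~Metger, and X.~Tan. Incompressibility and spectral gaps of random circuits. arXiv:2406.07478.
\bibitem{CG} D.~Coppersmith and E.~Grossman. Generators for certain alternating groups with applications to cryptography. \emph{SIAM J. Appl. Math.}, 29:624--627, 1975.
\bibitem{GIIKKT} A.~Golovnev, R.~Ilango, R.~Impagliazzo, V.~Kabanets, A.~Kolokolova, and A.~Tal. $\mathrm{AC}^0[p]$ lower bounds against MCSP via the coin problem. In \emph{Proceedings of ICALP}, 2019.
\bibitem{Gow} W.~T. Gowers. An almost $m$-wise independent random permutation of the cube. \emph{Combin. Probab. Comput.}, 5:119--130, 1996.
\bibitem{GM} M.~Gromov and V.~D. Milman. A topological application of the isoperimetric inequality. \emph{Amer. J. Math.}, 105:843--854, 1983.
\bibitem{Kas05} M.~Kassabov. Kazhdan constants for $\mathrm{SL}_n(\mathbb Z)$. \emph{Internat. J. Algebra Comput.}, 15:971--995, 2005. arXiv:math/0311487.
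\bibitem{Kas07} M.~Kassabov. Symmetric groups and expander graphs. \emph{Invent. Math.}, 170:327--354, 2007.
\bibitem{Kri} K.~Krinkin. A simple constructive bound on circuit size change under truth table perturbation. arXiv:2603.09379.
\bibitem{LS} S.~A. Lozhkin and A.~E. Shiganov. On a modification of Lupanov's method with more uniform distribution of fan-out. ECCC Report TR11-130, 2011.
\bibitem{Lup} O.~B. Lupanov. On a method of circuit synthesis. \emph{Izv. Vyssh. Uchebn. Zaved. Radiofiz.}, 1:120--140, 1958.
\bibitem{McC} W.~F. McColl. Complexity hierarchies for Boolean functions. \emph{Acta Inform.}, 11:71--77, 1978.
\bibitem{Nec} E.~I. Nechiporuk. On the complexity of schemes in some bases containing nontrivial elements with zero weights. \emph{Problemy Kibernet.}, 8:123--160, 1962.
\bibitem{PW} M.~S. Paterson and I.~Wegener. Nearly optimal hierarchies for network and formula size. \emph{Acta Inform.}, 23:217--221, 1986.
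\bibitem{Pip} N.~Pippenger. The shortest disjunctive normal form of a random Boolean function. \emph{Random Structures Algorithms}, 22:161--186, 2003.
\bibitem{Shl} Y.~Shalom. Bounded generation and Kazhdan's property (T). \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 90:145--168, 1999.
\bibitem{Sha} C.~E. Shannon. The synthesis of two-terminal switching circuits. \emph{Bell System Tech. J.}, 28:59--98, 1949.
\end{thebibliography}
\end{document}
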